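\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newcommand{\vr}{\varrho}
\newcommand{\rb}{\bar\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ls}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\tS}{\mathbb S}
\newcommand{\tA}{\mathbb A}
\newcommand{\CH}{\mathcal H}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CE}{\mathcal E}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CI}{\mathcal I}
\newcommand{\CT}{\mathcal T}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}

\title{Viscous shallow water with a moving shoreline:\\ global well-posedness near a lake at rest}
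\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove global well-posedness near a lake at rest for the two-dimensional viscous Saint-Venant system with a freely moving shoreline. No symmetry of the basin or of the data is assumed. The result is a special case of a theorem on the compressible Navier--Stokes system with pressure $\vr^\gamma$, degenerate viscosities $\vr^\theta$ and a physical vacuum boundary, in two and three dimensions. The energy decays like $t^{-(2\gamma-1)/(\gamma-\theta)}$, which is $t^{-3}$ for shallow water, and this rate is attained. Without friction we exclude basins that admit a rigid oscillation or rotation. For analytic basins this restriction is necessary.
\end{abstract}

\section{Introduction}

A barotropic fluid with density $\vr$, velocity $u$ and density dependent viscosity, moving in a given potential $V$, obeys
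\begin{gather}
\de_t\vr+\dv(\vr u)=0, \label{i1}\\
\de_t(\vr u)+\dv(\vr u\otimes u)+\nabla\pi(\vr)+\vr\nabla V+\kappa\vr u=\dv\big(\vr^\theta\,\tS(\nabla u)\big) \label{i2}
\end{gather}
in the region $\Omega_t=\{\vr(t,\cdot)>0\}\subset\R^d$, $d=2,3$. Here $\kappa\ge0$ is a friction coefficient, and
\[
\pi(\vr)=\frac{\gamma-1}{\gamma}\vr^\gamma,\qquad
\tS(E)=\mu\Big(E+E^T-\frac2d(\operatorname{tr}E)\,\mathbb I\Big)+\zeta(\operatorname{tr}E)\,\mathbb I,\qquad \mu,\zeta>0.
\]
The constant in $\pi$ only fixes the unit of density. Throughout the paper
\begin{equation}\label{range}
\gamma>1,\qquad 0<\theta\le1,\qquad \theta<\gamma-\tfrac13 .
\end{equation}
The domain is unknown. On $\Gamma_t=\de\Omega_t$ and at the initial time we require
\begin{equation}\label{i3}
\vr=0\ \text{ on }\Gamma_t,\qquad \Gamma_t\text{ moves with velocity }u,\qquad (\vr,u)|_{t=0}=(\vr_0,u_0)\ \text{ in }\Omega_0 .
\end{equation}
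Our solutions have bounded $\nabla u$ at almost every time, so the stress vanishes on $\Gamma_t$.

For $d=2$, $\gamma=2$, $\theta=1$ this is the viscous Saint-Venant system \cite{GP,Ma}. Then $\vr$ is the depth of the water, $V$ is the height of the bottom and $\Gamma_t$ is the shoreline. The viscous terms of \cite{BD} and \cite{Ma} correspond to $\zeta=\mu$ and $\zeta=3\mu$. For $\gamma\le2$ the range \eqref{range} also contains the laws $(\gamma-1)/2\le\theta\le\gamma-1$ given by the kinetic theory of gases.

We assume that $V\in C^\infty(\R^d)$, that $\Omega$ is a bounded connected component of $\{V<0\}$, and that $\nabla V\ne0$ on $\Gamma=\de\Omega$. The boundary may have several components. We put
\[
w=-V,\qquad \alpha=\frac1{\gamma-1},\qquad \rb=w^\alpha\mathbf 1_\Omega .
\]
Then $(\rb,0)$ is a stationary solution, the lake at rest. It has a physical vacuum boundary, which means that $\rb^{\gamma-1}$ is comparable to the distance from $\Gamma$.

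Global weak solutions with degenerate viscosity were constructed in \cite{BD,VY}. That theory does not follow the vacuum boundary and does not give uniqueness. Local well-posedness with a physical vacuum boundary is due to Coutand and Shkoller \cite{CS} and Jang and Masmoudi \cite{JM} for inviscid fluids. Gui, Wang and Wang \cite{GWW} treated constant viscosities in conormal Sobolev spaces. For the two-dimensional viscous Saint-Venant system, local well-posedness was proved by Li, Wang and Xin \cite{LWX}.

The global theory with degenerate viscosity has been developed under symmetry assumptions. Ou and Zeng \cite{OZ} studied one-dimensional flows under gravity. Luo, Xin and Zeng \cite{LXZ} proved asymptotic stability of Lane--Emden stars under radial perturbations. Recently Chen, Zhang and Zhu \cite{CZZ} and Wang, Zhang and Zhu \cite{WZZ} obtained global solutions for large spherically symmetric data, and Cao \cite{Cao} proved radial stability of expanding stars. To our knowledge, global existence and stability near an equilibrium were open for degenerate viscosities without symmetry, in particular for the shoreline problem.

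We settle this question for \eqref{i1}--\eqref{i3}. The plan comes from the work of Kreml, Ne\v{c}asov\'a and Piasecki \cite{KNP} on domains with prescribed motion. One fixes the domain by Lagrangian coordinates and treats the system as a perturbation of a linear one with maximal regularity. Decay then keeps $\int_0^t\nabla v\,d\tau$ small, where $v$ is the Lagrangian velocity, so that one chart serves for all times. In \cite{KNP} the decay is exponential and $\|\nabla v\|_{L_\infty}$ is integrable in time. Both properties fail here, by Theorem \ref{t3}. We prove instead that $\nabla v$ is integrable in time along each particle path, uniformly over the paths.

\subsection{Notation}

We write $a\ls a'$ if $a\le Ca'$, with $C$ independent of time and of the solution. We set
\[
\beta=\alpha\theta,\qquad r=\alpha+1-\beta\ge1,\qquad b=\frac{\alpha+2}{r}=\frac{2\gamma-1}{\gamma-\theta}.
\]
The last condition in \eqref{range} says that $2r>\beta-1$. Hence we can fix an integer $N$ with
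\begin{equation}\label{N}
N>5(\alpha+2),\qquad (N-5)\big(2r-(\beta-1)_+\big)>5(\beta+1).
\end{equation}
For shallow water $\alpha=\beta=r=1$, $b=3$, and one may take $N=16$.

Let $Z_j$ be finitely many smooth vector fields on $\overline\Omega$, tangent to $\Gamma$, which generate all such fields over $C^\infty(\overline\Omega)$. The functions $Z_jw/w$ are smooth. By $Z^I$ we denote a product of $|I|$ of these conormal derivatives. With $\|\cdot\|$ the norm of $L_2(\Omega)$, define
\begin{gather*}
|u|_k=\sum_{|I|\le k}\|w^{\beta/2}Z^Iu\|,\qquad |u|_{\infty,k}=\sum_{|I|\le k}\|Z^Iu\|_{L_\infty},\qquad \|u\|_{\CH_k}=|u|_k+|\nabla u|_k,\\
[u]=|u|_{\infty,0}+|\nabla u|_{\infty,2},\qquad \|u\|_{\CX}=\|u\|_{\CH_N}+|\nabla u|_{\infty,2},\\
\|v\|_{\CY(T)}^2=\int_0^T\big(\|v\|_\CX^2+\|v_t\|_{\CH}^2\big)\,dt,\qquad \CH=\CH_0 .
\end{gather*}
The spaces $\CH_k$, $\CX$, $\CY(T)$ consist of the functions with finite norm.

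Since $C^\infty(\overline\Omega)$ is dense in $\CH$ \cite{Ku}, the dual $\CH^*$ is a space of distributions on $\R^d$ supported in $\overline\Omega$. Its norm is $\|\cdot\|_*$, and $\|\mathbf f\|_{*,k}=\sum_{|I|\le k}\|Z^I\mathbf f\|_*$. A function on $\Omega$ is identified with its extension by zero. This extension commutes with the $Z_j$. In particular $\dv(w^\beta\Theta)$ is the functional $\varphi\mapsto-\int w^\beta\Theta:\nabla\varphi$. Similarly, $\rb\nabla F$ denotes $\varphi\mapsto-\int F\dv(\rb\varphi)$.

The flow of $\mathbf e=\nabla w/|\nabla w|^2$ identifies a neighbourhood of $\Gamma$ with $\Gamma\times(-w_0,w_0)$, with coordinates $(s,w)$. On the collar $U=\Gamma\times(0,w_0)$ we put
\[
\de_w=\mathbf e\cdot\nabla,\qquad D=w\de_w,\qquad \nabla_\tau=\nabla-\nabla w\,\de_w .
\]
Let $Y_j$ be smooth fields on $\Gamma$ spanning its tangent spaces, acting on the variable $s$. In $U$ we take the $Z_j$ to be $D$ and the $Y_j$, which gives equivalent norms. If a function is defined only in $U$, its norms are taken over $U$. We fix a cutoff $\chi=\chi(w)$ on $U$, equal to $1$ near $\Gamma$ and to $0$ for $w\ge w_0/2$, and extend it by zero. We also fix $\chi_0\in C_c^\infty(\Omega\setminus\overline U)$ with $\int\chi_0=1$.

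\subsection{Main results}

As is usual for vacuum boundaries, the data are described by a map $X_0=\mathrm{id}+\xi_0$ and a field $v_0$ on $\Omega$:
\begin{equation}\label{data}
\Omega_0=X_0(\Omega),\qquad \vr_0(X_0)\det\nabla X_0=\rb,\qquad u_0(X_0)=v_0 .
\end{equation}
We impose a compatibility condition of the type introduced in \cite{CCK},
\begin{equation}\label{comp}
\mathcal C_0:=\big\|\vr_0^{-1/2}\dv\big(\vr_0^\theta\,\tS(\nabla u_0)\big)\big\|_{L_2(\Omega_0)}<\infty .
\end{equation}
A \emph{strong solution} on $(0,T)$ is given by $v\in\CY(T)$ with $v(0)=v_0$. The maps $X(t)=\mathrm{id}+\xi(t)=X_0+\int_0^tv\,d\tau$ are required to be bi-Lipschitz, and the pair $(\vr,u)$ defined from $(X,v)$ as in \eqref{data} must solve \eqref{i1}--\eqref{i3}.

The first result is the local theory that we need.

\begin{Theorem}\label{t1}
There is $\delta_0>0$ with the following property. If $\xi_0,v_0\in\CX$, $[\xi_0]\le\delta_0$ and \eqref{comp} holds, then \eqref{i1}--\eqref{i3} has a unique strong solution on some interval $(0,T)$. A solution with $v\in\CY(T^*)$, $T^*<\infty$, and $[\xi(t)]\le\delta_0$ for $t<T^*$ can be continued beyond $T^*$.
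\end{Theorem}

Viscosity does not damp the rigid fields $\varphi(x)=x_0+Wx$, $W^T=-W$. We call a rigid field $\varphi\ne0$ a \emph{rigid mode} if
\begin{equation}\label{mode}
\nabla(\varphi\cdot\nabla V)=\omega^2\varphi\quad\text{in }\Omega\qquad\text{for some }\omega\ge0 .
\end{equation}
If $\omega>0$, then $\varphi$ is a gradient, hence constant, and $V$ is a parabola in the direction $\varphi$ plus a function constant in that direction. If $\omega=0$, then $\varphi\cdot\nabla V$ is constant and vanishes at the minimum of $V$, so the basin is rotationally symmetric. No other basin has a rigid mode.

The energy relative to the lake at rest is
\[
\CE(t)=\int_{\Omega_t}\Big(\frac12\vr|u|^2+\frac{\vr^\gamma}\gamma+\vr V\Big)dx-\int_\Omega\Big(\frac{\rb^\gamma}\gamma+\rb V\Big)dx .
\]
The main result is the following.

\begin{Theorem}\label{t2}
Assume that $\kappa>0$ or that there is no rigid mode. Then there are $\ep_0,C>0$ such that, whenever
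\begin{equation}\label{small}
\|\xi_0\|_\CX+\|v_0\|_\CX+\mathcal C_0\le\ep\le\ep_0,
\end{equation}
the strong solution is global, $\|v\|_{\CY(\infty)}\le C\ep$, and for all $t\ge0$
\begin{gather}
[\xi(t)]+\|\nabla(\vr^{\gamma-1}-w)\|_{L_\infty(\Omega_t)}\le C\ep,\qquad
\int_t^\infty\|\nabla u\|_{L_\infty(\Omega_\tau)}^2d\tau\le\frac{C\ep^2}{1+t},\label{res1}\\
0\le\CE(t)\le C\ep^2(1+t)^{-b},\label{res2}\\
\|\vr^{\gamma-1}-\rb^{\gamma-1}\|_{L_\infty(\R^d)}+\operatorname{dist}_H(\Gamma_t,\Gamma)\le C\,\CE(t)^{1/(d+\alpha+2)}.\label{res3}
\end{gather}
Here $\operatorname{dist}_H$ is the Hausdorff distance.
\end{Theorem}

By \eqref{res1} the physical vacuum condition holds uniformly in time. The next result shows that the rate and the hypothesis on the basin are sharp.

\begin{Theorem}\label{t3}
(i) Under the assumption of Theorem \ref{t2}, for each $\ep\in(0,\ep_0]$ there are smooth data satisfying \eqref{small} such that
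\[
\liminf_{t\to\infty}t^b\CE(t)>0,\qquad \int_0^\infty\|\dv u\|_{L_\infty(\Omega_t)}\,dt=\infty .
\]
(ii) Let $\kappa=0$ and suppose that a rigid mode satisfies \eqref{mode} in a neighbourhood of $\overline\Omega$, as every rigid mode does if $V$ is analytic. Then the conclusion of Theorem \ref{t2} fails for some arbitrarily small smooth data.
\end{Theorem}

\begin{Remark}
For shallow water and smooth data, \eqref{comp} means that $\tS(\nabla u_0)$ annihilates the normal to the shoreline. Condition \eqref{small} then follows from smallness of $\xi_0,v_0$ in $H^{N+1}(\Omega)$. We do not treat large data, or friction laws that are not proportional to $\vr u$.
\end{Remark}

Section 2 gives the Lagrangian form of the problem. Section 3 contains weighted inequalities and the linear theory, in which weighted $L_2$ maximal regularity replaces the $L_p$--$L_q$ theory of \cite{KNP}. Theorem \ref{t1} is proved in Section 4, and Theorems \ref{t2} and \ref{t3} in Section 5.

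The global argument has three steps. First, an inequality of {\L}ojasiewicz type (compare \cite{Si}) gives the decay of $\CE$. We interpolate this decay with a bound on high derivatives, in the spirit of Guo and Tice \cite{GT}. Second, integrating the momentum equation inward from the boundary gives a damped ordinary differential equation along each particle path. In one dimension this device goes back to \cite{KS}; see \cite{LXZ} for radial flows. Third, a nonlinear correction of the surface elevation closes the estimate of the highest derivatives.

\section{Lagrangian transformation}

Let $X=\mathrm{id}+\xi$ with $[\xi]$ small, so that $X$ is bi-Lipschitz on $\Omega$. We denote the Lagrangian variable by $y$ and put
\[
v=X_t,\qquad A=(\nabla X)^{-1},\qquad J=\det\nabla X .
\]
The continuity equation is solved by $\vr(t,X)=\rb/J$. Define
\begin{equation}\label{f}
f=wJ^{-1/\alpha}+V(X)-\ell(t)=w(J^{-1/\alpha}-1)+V(X)-V(y)-\ell(t),
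\end{equation}
where $\ell(t)$ is chosen so that $\int\chi_0f=0$. For shallow water, $f+\ell$ is the elevation of the water surface.

\begin{Lemma}
Equation \eqref{i2} is equivalent to
\begin{equation}\label{ME}
\rb v_t+\kappa\rb v+G=\dv(w^\beta\Sigma),\qquad \Sigma=\tA(\nabla X)\nabla v:=J^{1-\theta}\,\tS(\nabla vA)A^T,
\end{equation}
where
\begin{equation}\label{G}
G=G(X)=\rb A^T\nabla f=\frac1{\alpha+1}\dv\big(w^{\alpha+1}J^{1-\gamma}A^T\big)+\rb\nabla V(X).
\end{equation}
Moreover,
\begin{gather}
|\ell|+|f|_{\infty,0}+|\nabla f|_{\infty,1}\ls[\xi],\label{fLip}\\
\|G(X_1)-G(X_2)\|_*\ls\|X_1-X_2\|_\CH,\qquad \|G_t\|_*+|\ell'|\ls\|v\|_\CH,\label{Gt}
\end{gather}
and strong solutions satisfy
\begin{equation}\label{energy}
\CE'=-\CD,\qquad \CD=\int w^\beta J^{1-\theta}\,\tS(\nabla vA):\nabla vA\,dy+\kappa\int\rb|v|^2dy .
\end{equation}
\end{Lemma}

\begin{proof}
We have $\nabla_x=A^T\nabla_y$, $\dv(JA^T)=0$ and $\nabla\pi(\vr)=\vr\nabla\vr^{\gamma-1}$. Multiplying \eqref{i2} by $J$ gives \eqref{ME} and \eqref{G}. No boundary terms occur, since $\Sigma$ is bounded and $\beta>0$. Estimate \eqref{fLip} follows from \eqref{f}, because $w\nabla$ is a combination of the $Z_j$. Estimate \eqref{Gt} follows from the last expression in \eqref{G} and $\alpha\ge\beta$. Testing \eqref{ME} with $v$ gives \eqref{energy}.
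\end{proof}

We next integrate \eqref{ME} in the normal direction. On $U$ define
\[
M_mu(s,w)=\int_0^1\tau^mu(s,\tau w)\,d\tau,\qquad
\CI u=w^{-\beta}\int_0^wu\,dw'=M_{\beta-1}(w^{1-\beta}u).
\]
For a matrix field $B$ we can write $\dv B=\de_w(B\nabla w)+\CT B$, where $\CT$ is a first order operator with smooth coefficients that involves only the $Y_j$. Suppose that $|B|_1<\infty$ and $\dv(w^\beta B)\in L_1(\Omega)$. Then $\de_w(w^\beta B\nabla w)$ is integrable across $w=0$. Hence
\begin{equation}\label{traction}
B\nabla w+M_{\beta-1}(w\CT B)=\CI\dv(w^\beta B)\quad\text{in }U .
\end{equation}

The vector $n=JA^T\nabla w$ is normal to the images of the level sets of $w$. It equals $\operatorname{cof}(\mathbb I+\nabla_\tau\xi)\nabla w$, so it contains only tangential derivatives of $\xi$. From \eqref{G} we obtain
\begin{equation}\label{q}
q:=\CI G=w^r\Big(\frac{J^{-\gamma}}{\alpha+1}\,n+q_1\Big),\qquad
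q_1=M_\alpha\Big(\nabla V(X)+\frac{w\CT(J^{1-\gamma}A^T)}{\alpha+1}\Big).
\end{equation}

\section{Linear theory and auxiliary results}

\subsection{Weighted inequalities}

We use Hardy's inequalities \cite{Ku} in the form
\begin{equation}\label{Hardy}
\Big\|w^a\Big(u-\int\chi_0u\Big)\Big\|\ls\|w^{a+1}\nabla u\|\quad(a>-\tfrac12),\qquad
\|u/w\|\ls\|\nabla u\|\quad(u\in H^1_0).
\end{equation}
By the first one and Rellich's theorem, $u\mapsto w^au$ is compact from $\CH$ to $L_2$ whenever $a>a_0:=\max(\frac\beta2-1,-\frac12)$. We also have
\begin{gather}
|u|_{\infty,3}\ls|w^{1/2}\nabla u|_{\infty,3}+\|u\|_\CH,\label{sup}\\
\|\dv(w^\beta\Theta)\|_{*,N}+\|w^\beta u\|_{*,N}\ls|\Theta|_N+|u|_{N-1}.\label{dual}
\end{gather}
The first follows by integrating in $w$, and the second by moving one derivative to the test function. Identities for functions of limited regularity will be justified, without further comment, by mollifying along the flows of the $Z_j$.

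Part (a) of the next lemma is a weighted form of the usual conormal product estimate; see \cite{MR}.

\begin{Lemma}\label{l:prod}
(a) If $|I_1|+\dots+|I_l|\le k$, then
\[
\Big|\prod_jZ^{I_j}u_j\Big|_0\ls\sum_j|u_j|_k\prod_{i\ne j}|u_i|_{\infty,0}.
\]
Consequently $|\Phi(y,u)|_k\ls|u|_k$ if $\Phi$ is smooth, $\Phi(y,0)=0$ and $u$ ranges in a fixed compact set.

(b) For some $a>a_0$,
\begin{align}
|w^{1/2}u|_{\infty,3}&\ls|u|_{\infty,0}^{\frac\beta{\beta+1}}\;|u|_0^{\frac1{\beta+1}-\frac5N}\;|u|_N^{\frac5N},\label{I1}\\
|w^ru|_{\infty,2}&\ls\|w^au\|^{1-\frac5N}\;|w^ru|_{N-1}^{\frac5N}.\label{I2}
\end{align}
\end{Lemma}

\begin{proof}
Cover $\Omega$ by an interior domain and dyadic layers $\Gamma\times(\lambda,4\lambda)$. Rescale each layer to $\Gamma\times(1,4)$. The $Z_j$ become ordinary derivatives, and $w$ is comparable to $\lambda$. Summing the classical Gagliardo--Nirenberg product estimate over the layers gives (a).

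On a rescaled layer $\|u\|_{H^k}\ls\lambda^{-(\beta+1)/2}|u|_k$. Since $d\le3$,
\[
\|u\|_{C^3}\ls\|u\|_{L_2}^{1-5/N}\|u\|_{H^N}^{5/N},\qquad
\|u\|_{C^2}\ls\|u\|_{L_2}^{1-5/N}\|u\|_{H^{N-1}}^{5/N}.
\]
In the first inequality, bound the power $\beta/(\beta+1)$ of $\|u\|_{L_2}$ by the supremum. The remaining factors produce $\lambda^{-1/2}$, which gives \eqref{I1}. Apply the second inequality to $w^ru$, whose $L_2$ norm on the rescaled layer is at most $C\lambda^{r-a-1/2}\|w^au\|$. The total power of $\lambda$ is
\[
\Big(1-\frac5N\Big)\Big(r-a-\frac12\Big)-\frac5N\cdot\frac{\beta+1}2 .
\]
By \eqref{N} it is positive for $a$ close to $a_0$.
\end{proof}

By Young's inequality and the compactness above, for every $\eta>0$
\begin{equation}\label{Young}
\begin{aligned}
|w^{1/2}u|_{\infty,3}&\le\eta\big(|u|_{\infty,0}+|u|_N\big)+C_\eta|u|_0,\\
|w^ru|_{\infty,2}&\le\eta\big(\|u\|_\CH+|w^ru|_{N-1}\big)+C_\eta\|w^{\alpha/2}u\| .
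\end{aligned}
\end{equation}

Let $P$ be the orthogonal projection in $L_2(\rb\,dy)$ onto the rigid fields. The following weighted Ne\v{c}as and Korn inequalities are of a known type \cite{KO}; we include a proof.

\begin{Lemma}\label{l:Korn}
We have
\[
|w^{\alpha-\beta}F|_0\ls\|\rb\nabla F\|_*+\Big|\int\chi_0F\Big|,\qquad
\|u-Pu\|_\CH\ls|\nabla u+\nabla u^T|_0 .
\]
If $[\xi]$ is small, then also $|w^{\alpha-\beta}f|_0\ls\|G\|_*$.
\end{Lemma}

\begin{proof}
We first show that
\begin{equation}\label{Necas}
\Big\|w^a\Big(u-\int\chi_0u\Big)\Big\|\ls\|w^a\nabla u\|_{H^{-1}(\Omega)},\qquad a>-\tfrac12 .
\end{equation}
Take a Whitney cover by balls $B_j$ of bounded overlap, with a partition of unity $\phi_j$ such that $|\nabla\phi_j|\ls1/w$. Let $u_j$ be the mean of $u$ over $B_j$. The Ne\v{c}as inequality on a ball \cite[Chapter IV]{BF} is scale invariant and reads
\[
\|u-u_j\|_{L_2(B_j)}\le C\sup\Big\{\int u\dv\psi:\ \psi\in C_c^\infty(B_j),\ \|\nabla\psi\|\le1\Big\}.
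\]
Multiply by the value of $w^a$ at the centre, square and sum. For $\tilde u=\sum\phi_ju_j$ we have $\nabla\tilde u=\sum(u_j-u)\nabla\phi_j$, and so
\[
\|w^a(u-\tilde u)\|+\|w^{a+1}\nabla\tilde u\|\ls\|w^a\nabla u\|_{H^{-1}}.
\]
Applying \eqref{Hardy} to $\tilde u$ gives \eqref{Necas}.

By \eqref{Hardy}, the maps $\psi\mapsto w^{-\beta/2}\psi$ and $\psi\mapsto w^{-\beta/2}(\nabla X)\psi$ are bounded from $H^1_0$ to $\CH$. For the second we use $|\nabla^2X|\ls1/w$. Thus \eqref{Necas} with $a=\alpha-\beta/2$ gives the estimates of $F$ and $f$.

Every second derivative of $u$ is a combination of first derivatives of $\nabla u+\nabla u^T$. Therefore \eqref{Necas} with $a=\beta/2$ gives $|\nabla u-W|_0\ls|\nabla u+\nabla u^T|_0$, where $W$ is the antisymmetric part of $\int\chi_0\nabla u$. Now \eqref{Hardy} and the boundedness of $P$ on $\CH$ give Korn's inequality.
\end{proof}

\begin{Lemma}\label{l:aver}
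The operator $M_m$ commutes with $D$ and the $Y_j$. It is bounded for $|\cdot|_{\infty,k}$ if $m>-1$, and for $|\cdot|_k$ if $m>(\beta-1)/2$. In the latter case
\begin{equation}\label{bil}
|M_m(u_1Du_2)|_N\ls|u_1|_{\infty,1}|u_2|_N+|u_1|_N|u_2|_{\infty,1}.
\end{equation}
\end{Lemma}

\begin{proof}
The dilation $u\mapsto u(s,\tau w)$ commutes with $D$ and $Y_j$, and its norm for $|\cdot|_0$ is at most $\tau^{-(\beta+1)/2}$. This proves the first statements. Integration by parts in $\tau$ gives $M_mD=1-(m+1)M_m$, so $M_mD$ is bounded too. For $|I|\le N$,
\[
Z^I(u_1Du_2)=D(u_1Z^Iu_2)-Du_1\,Z^Iu_2+[Z^I,u_1]Du_2 .
\]
The commutator is estimated by Lemma \ref{l:prod}(a), applied to $Zu_1$ and $Du_2$ with $k=N-1$.
\end{proof}

\begin{Lemma}\label{l:mult}
Let $\Lambda$ be supported in $\operatorname{supp}\chi$, with $Z^I\Lambda\in L_1$ for $|I|<N$, and let $Q=\CI\Lambda$. If $|m|_{\infty,1}+|\de_wm|_{\infty,1}\le\delta$, then
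\[
\|m\Lambda\|_{*,N}\ls\delta\|\Lambda\|_{*,N}+|Q|_{\infty,1}\big(|m|_N+|\de_wm|_{N-1}\big).
\]
\end{Lemma}

\begin{proof}
For $\psi\in C_c^\infty(U)$ put $\varphi=\int_w^{w_0}\psi\,dw'$. Then
\[
\iint w^\beta Q\psi\,dw\,ds=\iint\Lambda\varphi\,dw\,ds,\qquad |\varphi|_0+|\de_w\varphi|_0\ls|\psi|_0 .
\]
Write $\varphi=(1-\Delta_\Gamma)\tilde\varphi$. Elliptic regularity on $\Gamma$ gives $\|\tilde\varphi\|_\CH+\sum_j\|Y_j\tilde\varphi\|_\CH\ls|\psi|_0$. Moving one tangential derivative to $\Lambda$, we get $|Q|_0\ls\|\Lambda\|_{*,1}$. Since $\CI Y_j\Lambda=Y_jQ$ and $\CI D\Lambda=(D+\beta-1)Q$, it follows that
\begin{equation}\label{QN}
|Q|_{N-1}\ls\|\Lambda\|_{*,N}.
\end{equation}

After a cutoff we may assume that $m$ vanishes near $w=w_0$. Let $|I|\le N$. The function $m$ is Lipschitz, so $\|mZ^I\Lambda\|_*\ls\delta\|\Lambda\|_{*,N}$. As $\Lambda=\de_w(w^\beta Q)$, the difference $Z^I(m\Lambda)-mZ^I\Lambda$ is a combination of terms
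\[
\de_w\big(w^\beta Z^{I'}m\,Z^{I''}Q\big)\quad(|I'|\ge1),\qquad w^\beta Z^{I'}\de_wm\,Z^{I''}Q,
\]
with $|I'|+|I''|\le N$ and $|I''|\le N-1$. For the first type, apply Lemma \ref{l:prod}(a) to $Zm$ and $Q$ with $k=N-1$. For the second type, apply it to $\de_wm$ and $Q$ with $k=N-1$ if $|I'|+|I''|<N$. If both $I'$ and $I''$ are nonempty, apply it to $Z\de_wm$ and $ZQ$ with $k=N-2$. The only remaining case is $Z^{I'}=ZZ^{I_1}$ with $|I_1|=N-1$ and $I''$ empty. There we write
\[
Z^{I'}\de_wm\,Q=Z(Z^{I_1}\de_wm\,Q)-Z^{I_1}\de_wm\,ZQ
\]
and move the outer $Z$ to the test function. Together with \eqref{QN} this proves the lemma.
\end{proof}

\subsection{Maximal regularity}

Consider
\begin{equation}\label{lin1}
\rb u_t+\kappa\rb u-\dv\big(w^\beta\tS(\nabla u)\big)=\mathbf f,\qquad u(0)=v_0 .
\end{equation}

\begin{Proposition}\label{p1}
Let $0\le k\le N$ and $T\le T_1<\infty$. If the right-hand side below is finite, \eqref{lin1} has a unique solution in $L_2(0,T;\CH)$, and
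\[
\sup_t\sum_{|I|\le k}\|w^{\alpha/2}Z^Iu\|^2+\int_0^T\|u\|_{\CH_k}^2
\le C(T_1)\Big(\sum_{|I|\le k}\|w^{\alpha/2}Z^Iv_0\|^2+\int_0^T\|\mathbf f\|_{*,k}^2\Big).
\]
If moreover $v_0\in\CH$, $\mathbf f_t\in L_2(0,T;\CH^*)$, and the value $u_t(0)$ given by the equation lies in $L_2(\rb\,dy)$, then
\[
\sup_t\|w^{\alpha/2}u_t\|^2+\int_0^T\|u_t\|_\CH^2\le C(T_1)\Big(\|w^{\alpha/2}u_t(0)\|^2+\int_0^T\|\mathbf f_t\|_*^2\Big).
\]
\end{Proposition}

\begin{proof}
The spaces $\CH\subset L_2(\rb\,dy)\subset\CH^*$ form a Gelfand triple. By Lemma \ref{l:Korn}, the viscous form plus the scalar product of $L_2(\rb\,dy)$ is coercive on $\CH$. The case $k=0$ is then J.-L.~Lions' existence and uniqueness theorem for coercive parabolic problems, with its energy identity \cite[Chapter 3]{LM}. For the last statement, solve the differentiated problem and integrate in time.

The field $Z^Iu$ solves \eqref{lin1} with right-hand side $Z^I\mathbf f+\mathbf c_I$. Since $Z_jw/w$ is smooth,
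\begin{equation}\label{commut}
\|\mathbf c_I\|_*\ls\|u\|_{\CH_{|I|-1}}+\sum_{|I'|<|I|}\|\rb Z^{I'}u_t\|_* .
\end{equation}
The last sum is estimated from the equations for $Z^{I'}u$. We conclude by induction on $k$. Each step is justified by difference quotients along the flow of $Z_j$, which preserves $\Omega$ and multiplies $w$ by a smooth positive factor.
\end{proof}

The normal derivative is recovered from \eqref{traction}. Note that
\begin{equation}\label{symbol}
\tS(p\otimes n)n=\mu|n|^2p+(\nu-\mu)(p\cdot n)n,\qquad \nu=2\mu(1-1/d)+\zeta,
\end{equation}
is an invertible linear function of $p$ for every $n\ne0$.

\begin{Lemma}\label{l:normal}
Let $u\in\CH_N$ and $\mathbf t=\tS(\nabla u)\nabla w+M_{\beta-1}(w\CT\tS(\nabla u))$. If $|\mathbf t|_{\infty,2}<\infty$, then $u\in\CX$ and
\[
|\nabla u|_{\infty,2}\ls|\mathbf t|_{\infty,2}+|w^{1/2}\nabla u|_{\infty,3}+\|u\|_\CH .
\]
\end{Lemma}

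\begin{proof}
In $U$ we have $\nabla u=\de_wu\otimes\nabla w+\nabla_\tau u$. By \eqref{symbol}, $\nabla u$ is a combination with smooth coefficients of $\mathbf t$, $\nabla_\tau u$ and $M_{\beta-1}(w\CT\tS(\nabla u))$. The estimate follows from \eqref{sup} and Lemma \ref{l:aver}.

By \eqref{I1}, its right-hand side is finite once $\nabla u$ is bounded. To see that it is, let $\varpi=(w/(w+\eta))^{(\beta+1)/2}$ with $\eta>0$. The Sobolev embedding on layers shows that $\varpi\nabla u$ is bounded. The weight $\varpi$ is increasing, $|Z^I\varpi|\ls\varpi\le1$, and $\varpi(w)\le\tau^{-(\beta+1)/2}\varpi(\tau w)$. Since $\int_0^1\tau^{\beta/2-1}d\tau<\infty$, the same representation of $\nabla u$ gives
\[
|\varpi\nabla u|_{\infty,0}\ls|\mathbf t|_{\infty,0}+|w^{1/2}\varpi\nabla u|_{\infty,1}+\|u\|_\CH
\]
uniformly in $\eta$. Apply \eqref{Young} to the middle term, absorb $|\varpi\nabla u|_{\infty,0}$, and let $\eta\to0$.
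\end{proof}

\subsection{An estimate uniform in time}

We shall use an elementary fact about functions of time with values in a Hilbert space. If $x'+y=g$ on an interval of length one, then in the $L_2$ norms over that interval
\begin{equation}\label{time}
\|y\|_{L_2}\ls\|x\|_{L_2}+\|g\|_{L_2}+\|y'\|_{L_2}.
\end{equation}
Indeed, testing with a bump function bounds a mean of $y$, and $y'$ bounds the deviation from that mean. By summation, \eqref{time} holds on $(0,T)$ for $T\ge1$ with a constant independent of $T$. It holds for all $T$ if $\|y(0)\|$ is added on the right.

The linearization of \eqref{ME} and \eqref{f} at the lake at rest is
\begin{gather}
\rb v_t+\kappa\rb v-\dv\big(w^\beta\tS(\nabla v)\big)+\rb\nabla F=\mathbf f,\label{lin2}\\
F_t+\frac w\alpha\dv v+\nabla w\cdot v=wg_1+g_2 .\label{lin3}
\end{gather}
Put $\|F\|_{\CF_k}=\sum_{|I|\le k}\|\rb\nabla Z^IF\|_*+|w^{\alpha-\beta}F|_k$.

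\begin{Proposition}\label{p2}
Let $v\in L_2(0,T;\CH_N)$ and $F$ solve \eqref{lin2}--\eqref{lin3}, with $\int\chi_0F=0$. Then, uniformly in $T$,
\begin{align*}
\int_0^T\big(\|v\|_{\CH_N}^2+\|F\|_{\CF_N}^2\big)\ls{}&\sum_{|I|\le N}\big(\|w^{\alpha/2}Z^Iv(0)\|^2+\|w^{(\alpha-1)/2}Z^IF(0)\|^2\big)\\
&+\int_0^T\big(\|\mathbf f\|_{*,N}^2+|g_1|_N^2+\|g_2\|_{\CH_N}^2+\|v\|_\CH^2\big).
\end{align*}
\end{Proposition}

\begin{proof}
Assume that the right-hand side is finite. Since $(\alpha-1)/2>a_0$,
\[
\|\rb\nabla F\|_*\ls\|w^{(\alpha-1)/2}F\|,\qquad
\|w^{(\alpha-1)/2}F_t\|\ls\|v\|_\CH+|g_1|_0+\|g_2\|_\CH .
\]
The same holds for conormal derivatives, so the energy identities below are legitimate.

We first work at order zero, without using $\int\chi_0F=0$. Test \eqref{lin2} with $v$ and \eqref{lin3} with $\alpha w^{\alpha-1}F$. The coupling terms cancel, and
\[
\frac12\frac d{dt}\int\big(\rb|v|^2+\alpha w^{\alpha-1}F^2\big)+\int w^\beta\tS(\nabla v):\nabla v
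\le\langle\mathbf f,v\rangle+\alpha\int w^{\alpha-1}F(wg_1+g_2).
\]
The field $\varphi=\chi g_2\mathbf e$ satisfies $\dv(\rb\varphi)=\alpha w^{\alpha-1}\chi g_2+\rb\dv\varphi$. Hence the last integral is at most $C\|F\|_{\CF_0}(|g_1|_0+\|g_2\|_\CH)$.

Next apply \eqref{time} in $\CH^*$, with $x=\rb v$ and $y=\rb\nabla F$. Together with Lemma \ref{l:Korn} it gives
\[
\int_0^T\|F\|_{\CF_0}^2\ls\|w^{(\alpha-1)/2}F(0)\|^2+\int_0^T\Big(\|v\|_\CH^2+\|\mathbf f\|_*^2+|g_1|_0^2+\|g_2\|_\CH^2+\Big|\int\chi_0F\Big|^2\Big).
\]
By Korn's and Young's inequalities, and by \eqref{lin2} for $\rb v_t$, we obtain
\begin{multline*}
\int_0^T\big(\|v\|_\CH^2+\|F\|_{\CF_0}^2+\|\rb v_t\|_*^2\big)\ls\|w^{\alpha/2}v(0)\|^2+\|w^{(\alpha-1)/2}F(0)\|^2\\
+\int_0^T\Big(\|\mathbf f\|_*^2+|g_1|_0^2+\|g_2\|_\CH^2+|v|_0^2+\Big|\int\chi_0F\Big|^2\Big).
\end{multline*}

Apply this to $(Z^Iv,Z^IF)$ with $|I|=k\ge1$. The commutators in \eqref{lin2} are bounded in $\CH^*$ by the right-hand side of \eqref{commut} and by $\|F\|_{\CF_{k-1}}$. Those in \eqref{lin3} have the form $w\tilde g_1+\tilde g_2$, with $|\tilde g_1|_0+\|\tilde g_2\|_\CH\ls\|v\|_{\CH_{k-1}}$. Finally $|Z^Iv|_0\ls\|v\|_{\CH_{k-1}}$ and $|\int\chi_0Z^IF|\ls\|F\|_{\CF_0}$. Induction on $k$ completes the proof.
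\end{proof}

\section{Local well-posedness}

\subsection{Linearization and nonlinear estimates}

Since $\tA(\mathbb I)=\tS$, equation \eqref{ME} is \eqref{lin1} with $u=v$ and
\begin{equation}\label{Theta}
\mathbf f=\dv(w^\beta\Theta)-G(X),\qquad \Theta=\big(\tA(\nabla X)-\tA(\mathbb I)\big)\nabla v .
\end{equation}
Let $[\xi_0]\le\delta_0$ and
\begin{equation}\label{L}
\|\xi_0\|_\CX+\|v_0\|_\CH+\sum_{|I|\le N}\|w^{\alpha/2}Z^Iv_0\|+\mathcal C_0\le L .
\end{equation}
For $K\ge1$ let $\mathcal B$ be the set of $v\in\CY(T)$ such that
\[
v(0)=v_0,\qquad \int_0^T\big(\|v\|_{\CH_N}^2+\|v_t\|_\CH^2\big)\le K^2,\qquad \int_0^T|\nabla v|_{\infty,2}^2\le1 .
\]
It is closed in $L_2(0,T;\CH)$. It contains the constant $v_0$ if $T\|v_0\|_\CX^2\le1$.

Take $v\in\mathcal B$ and $X=X_0+\int_0^tv$. For $T$ small in terms of $K$ and $\delta_0$, we have $[\xi]\le2\delta_0$. Using \eqref{I1} we also have
\[
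\|\xi\|_\CX+\|v\|_\CH+|w^{1/2}\nabla\xi|_{\infty,3}\le C_L
\]
at every time, where $C_L$ does not depend on $K$. Lemma \ref{l:prod}(a), \eqref{G} and \eqref{q} give
\begin{equation}\label{locest}
\begin{gathered}
|\Theta|_N\le C\delta_0|\nabla v|_N+C_L|\nabla v|_{\infty,0},\qquad
|\Theta_t|_0\le C\delta_0|\nabla v_t|_0+C_L|\nabla v|_{\infty,0},\\
|\Theta|_{\infty,2}\le C\delta_0|\nabla v|_{\infty,2},\qquad
|w\Theta|_{\infty,3}\le C_L|w^{1/2}\nabla v|_{\infty,3},\\
\|G\|_{*,N}+\|G_t\|_*+|w^{1-\beta}G|_{N-1}+|q|_{\infty,2}\le C_L .
\end{gathered}
\end{equation}

\subsection{Fixed point argument}

Let $u=\mathcal Sv$ solve \eqref{lin1} with the right-hand side \eqref{Theta}. Since $v(0)=v_0$, we have $\|w^{\alpha/2}u_t(0)\|\le C_L$ by \eqref{comp} and \eqref{fLip}. Proposition \ref{p1}, \eqref{dual} and \eqref{locest} yield
\[
\sup_t\|w^{\alpha/2}u_t\|^2+\int_0^T\big(\|u\|_{\CH_N}^2+\|u_t\|_\CH^2\big)\le C_L+C\delta_0^2K^2\le K^2,
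\]
provided $\delta_0$ is small and $K=K(L)$ is large. We fix this $K$. Multiplying the equation by $w^{1-\beta}$, we also get $\int_0^T|w^ru_t|_{N-1}^2\le C_L'$. Here and below $C_L'$ may depend on $K(L)$.

Apply \eqref{traction} to $B=\tS(\nabla u)+\Theta$. The field $\mathbf t$ of Lemma \ref{l:normal} is
\[
\mathbf t=q+M_{\beta-1}\big(w^r(u_t+\kappa u)-w\CT\Theta\big)-\Theta\nabla w .
\]
We use \eqref{locest} and then \eqref{Young} for $\nabla u$, $\nabla v$ and $u_t$. The norms that carry the factor $C_\eta$ are bounded uniformly in time. After absorbing $|\nabla u|_{\infty,0}$, Lemma \ref{l:normal} gives, for small $\eta$,
\[
\Big(\int_0^T|\nabla u|_{\infty,2}^2\Big)^{1/2}\le C\delta_0+C_L'\big(\eta+C_\eta T^{1/2}\big).
\]
This is at most $1$ if we choose $\delta_0$, then $\eta$, then $T$ small. Hence $\mathcal S$ maps $\mathcal B$ into itself.

For $v_1,v_2\in\mathcal B$,
\[
|\Theta_1-\Theta_2|_0+\|G(X_1)-G(X_2)\|_*\ls\delta_0\|v_1-v_2\|_\CH+\big(1+|\nabla v_2|_{\infty,0}\big)\int_0^t\|v_1-v_2\|_\CH\,d\tau .
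\]
By Proposition \ref{p1} with $k=0$, the map $\mathcal S$ has Lipschitz constant $C(\delta_0+T^{1/2})<1$ in $L_2(0,T;\CH)$. Its fixed point is a strong solution on an interval of length
\begin{equation}\label{Tloc}
T=\min\big\{T(L),\|v_0\|_\CX^{-2}\big\}.
\end{equation}
The same difference estimate, on successive short intervals, gives uniqueness.

Finally, let $v\in\CY(T^*)$ be a solution with $[\xi]\le\delta_0$. By Proposition \ref{p1} and the estimates \eqref{locest}, the quantity \eqref{L} for $(\xi(t),v(t))$ is bounded on $(0,T^*)$. Since $\|v\|_\CX^2$ is integrable, there are $t_j\to T^*$ with $(T^*-t_j)\|v(t_j)\|_\CX^2\to0$. By \eqref{Tloc}, the solution started at $t_j$ exists beyond $T^*$ for large $j$. This proves Theorem \ref{t1}. \qed

\section{Global well-posedness}

Assume the hypotheses of Theorem \ref{t2}, and let $v\in\CY(T)$ be a solution. Put $\hat f=w^{\alpha-\beta}f$ and
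\begin{align*}
R(t)&=\|v\|_\CH+|w^{1/2}\nabla v|_{\infty,3}+|w^{1/2}\hat f|_{\infty,3}+|w^rv_t|_{\infty,2},\\
k(t)&=R(t)+|\nabla v|_{\infty,2}+|\hat f|_{\infty,1}+|q|_{\infty,2},\qquad\qquad \Xi(t)=\|\xi\|_{\CH_N}.
\end{align*}
We shall see that $R$ is integrable in time, that $k$ is of size $1/t$ on average, and that $\Xi$ grows at most like $t^{1/2}$. Define
\[
\|k\|_\CK^2=\sup_{0\le t\le T}(1+t)\int_t^Tk^2d\tau,
\]
\[
\CN(T)=\sup_{t\le T}\big([\xi]+|w^{1/2}\nabla\xi|_{\infty,3}\big)+\|k\|_\CK+\Big(\int_0^T\big(\|v\|_{\CH_N}^2+|\hat f|_N^2\big)dt\Big)^{1/2}.
\]
By Lemma \ref{l:prod} and \eqref{q}, $\CN$ is finite and continuous, and $\CN(0+)\ls\ep$. In Sections 5.1--5.3 we assume that
\begin{equation}\label{boot}
\CN(T)\le\delta,\qquad \ep\le\delta\le\delta_1,
\end{equation}
where $\delta_1\le\delta_0$ is a small fixed number. All constants are independent of $T$, $\ep$ and $\delta$.

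We record one consequence. Since $|\Xi'|\le\|v\|_{\CH_N}$, integration by parts and Hardy's inequality in time give
\begin{equation}\label{kXi}
\int_0^Tk^2\Xi^2\le\|k\|_\CK^2\Big(\Xi(0)^2+2\int_0^T\frac{\Xi|\Xi'|}{1+t}\Big)\ls\delta^2\Big(\Xi(0)^2+\int_0^T|\Xi'|^2\Big)\ls\delta^4 .
\end{equation}

\subsection{Algebraic decay}

\begin{Lemma}\label{l:obs}
If $[t,t+1]\subset[0,T]$, then
\[
\int_t^{t+1}\big(\|v\|_\CH^2+\|G\|_*^2\big)\ls\int_t^{t+1}\CD .
\]
\end{Lemma}

\begin{proof}
By \eqref{time}, \eqref{ME} and \eqref{Gt}, the integral of $\|G\|_*^2$ is bounded by that of $\|v\|_\CH^2$. Lemma \ref{l:Korn} gives $\|v-Pv\|_\CH\ls\CD^{1/2}+\delta\|v\|_\CH$. If $\kappa>0$, then also $\|Pv\|_\CH\ls\CD^{1/2}$, and we are done.

Let $\kappa=0$, and suppose that no choice of $\delta_1$ and of the constant works. After translating time we find solutions $v_j$ on $(0,1)$ with $\sup_t[\xi_j]\to0$ and $c_j^{-2}\int_0^1\CD_j\to0$, where $c_j^2=\int_0^1\|v_j\|_\CH^2$. Then $(v_j-Pv_j)/c_j\to0$ in $L_2(0,1;\CH)$. The sequence $G_j/c_j$ is bounded in $H^1(0,1;\CH^*)$. By \eqref{ME}, $Pv_j/c_j$ is bounded in $H^1(0,1)$. Along a subsequence, $v_j/c_j$ therefore converges strongly to a nonzero function $\psi(t)$ with values in the rigid fields, and $G_j/c_j$ converges weakly to some $G_\infty$.

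By \eqref{G}, the derivative $G'(X_j)$ tends to $G'(\mathrm{id})$ as an operator from $\CH$ to $\CH^*$. On rigid fields $G'(\mathrm{id})\varphi=\rb\,\mathcal L\varphi$, where $\mathcal L\varphi=\nabla(\varphi\cdot\nabla V)$. In the limit,
\[
\rb\psi_t+G_\infty=0,\qquad \de_tG_\infty=\rb\,\mathcal L\psi,\qquad\text{so that}\qquad\psi_{tt}+\mathcal L\psi=0 .
\]
Thus the span of the values of $\psi$ is a nontrivial space of rigid fields invariant under $\mathcal L$. On this space $\mathcal L$ is symmetric and nonnegative, because
\[
\int\rb\,\mathcal L\varphi_1\cdot\varphi_2=\alpha\int w^{\alpha-1}(\varphi_1\cdot\nabla V)(\varphi_2\cdot\nabla V).
\]
Any eigenvector is a rigid mode, which is a contradiction.
\end{proof}

The force $G$ does not control the energy linearly. The Lipschitz bound \eqref{fLip} gives the following substitute.

\begin{Lemma}\label{l:Loj}
We have $0\le\CE\ls\|w^{\alpha/2}v\|^2+\int w^{\alpha-1}f^2$. For $0<\lambda\le w_0/2$,
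\begin{equation}\label{Loj}
\CE\ls\lambda^{-r}\big(\|v\|_\CH^2+\|G\|_*^2\big)+\delta^2\lambda^{\alpha+2}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\mathcal O=\Omega\cup(\Gamma\times(-w_0/2,0])$, which contains $\Omega_t$, and let $\Pi(h)=h_+^{\alpha+1}/(\alpha+1)$. The potential part of $\CE$ is the value at $c=0$ of
\[
\int_{\mathcal O}\Big(\frac{\vr^\gamma}\gamma-\vr(w+c)+\Pi(w+c)\Big)dx .
\]
The integrand is nonnegative by Young's inequality. The integral is convex in $c$ and is critical at $c=0$, since $\int\vr=\int\rb$. We may therefore bound it by its value at $c=\ell$.

In $\Omega_t$, with $h=\vr^{\gamma-1}$, we have $w+\ell=h-f$. The integrand is
\begin{equation}\label{Breg}
\Pi(h-f)-\Pi(h)+\Pi'(h)f\ls f^2(h+|f|)^{\alpha-1}.
\end{equation}
Here $h$ is comparable to $w(y)$, and $|f(s,w)-f(s,0)|\le C\delta w$ in $U$. So $\Omega_t$ contributes at most $C\int w^{\alpha-1}f^2+C\int_\Gamma|f|^{\alpha+2}$.

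To treat the rest of $\mathcal O$, extend $\xi$ to $w<0$ by $\xi(s,w)=\xi(s,0)$. The extended map $X$ is a small Lipschitz perturbation of the identity. Each point of $\mathcal O\setminus\Omega_t$ is thus $X(s,w')$ with $w'\le0$, and there $w(X)+\ell\le-f(s,0)+w'/2$. This region contributes at most $C\int_\Gamma|f|^{\alpha+2}$.

Since $|f(s,w)|\ge|f(s,0)|/2$ for $0\le w\le|f(s,0)|$, we have $\int_\Gamma|f|^{\alpha+2}\ls\int w^{\alpha-1}f^2$. This proves the first claim.

For $w\ge\lambda$ we have $w^{\alpha-1}\le\lambda^{-r}w^{2\alpha-\beta}$. For $w\le\lambda$ the Lipschitz bound gives
\[
f(s,w)^2\ls\lambda^{\beta-2\alpha-1}\int_\lambda^{2\lambda}w'^{\,2\alpha-\beta}f(s,w')^2dw'+\delta^2\lambda^2 .
\]
Hence $\int w^{\alpha-1}f^2\ls\lambda^{-r}|\hat f|_0^2+\delta^2\lambda^{\alpha+2}$. Lemma \ref{l:Korn} now gives \eqref{Loj}.
\end{proof}

We keep track separately of the low norm of the data,
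\[
\ep_*^2=\CE(0)+\|v_0\|_\CH^2+\|w^{\alpha/2}v_t(0)\|^2 .
\]
By Lemma \ref{l:Loj}, \eqref{fLip} and \eqref{small}, $\ep_*\ls\ep$.

\begin{Lemma}\label{l:decay}
There is a fixed $\sigma>0$ such that, with $\delta_*=\delta(\ep_*/\delta)^\sigma$,
\[
\CE(t)\ls\delta^2(1+t)^{-b},\qquad \int_0^T\big(\|v\|_\CH^2+\|v_t\|_\CH^2\big)\ls\ep^2,\qquad \int_0^T(1+t)^{1+\sigma}R^2\ls\delta_*^2 .
\]
In particular $\int_0^TR\,dt\ls\delta_*$.
\end{Lemma}

\begin{proof}
\emph{Step 1: the energy.} Let $\CE_j=\CE(j)$. Since $\CE$ is nonincreasing, Lemmas \ref{l:obs} and \ref{l:Loj} give
\[
\CE_{j+1}\le C_1\lambda^{-r}(\CE_j-\CE_{j+1})+C\delta^2\lambda^{\alpha+2}.
\]
Choose $\lambda^r=2bC_1/(j+j_0)$ with $j_0$ large and fixed. Then
\[
\Big(1+\frac{2b}{j+j_0}\Big)\CE_{j+1}\le\CE_j+C\delta^2(j+j_0)^{-1-b}.
\]
Induction gives $\CE_j\ls\delta^2(j+j_0)^{-b}$. Hence $\CE(t)\ls\min\{\ep_*^2,\delta^2(1+t)^{-b}\}$.

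Let $0\le b'<b$. Integrate $(1+t)^{b'}\CD$ by parts, using \eqref{energy}, and apply Lemma \ref{l:obs}. We get
\begin{equation}\label{low}
\int_0^T(1+t)^{b'}\big(\|v\|_\CH^2+\|G\|_*^2\big)\ls\delta^2(\ep_*/\delta)^{2(1-b'/b)}.
\end{equation}
If $T<1$, this follows instead from $\|v\|_\CH^2\ls\CD+\CE$, from $\|G(0)\|_*\ls\ep_*$ and from \eqref{Gt}.

\emph{Step 2: the time derivative.} Differentiate \eqref{ME} in time and test with $v_t$. By Korn's inequality and \eqref{Gt},
\[
\frac d{dt}\|w^{\alpha/2}v_t\|^2+c\|v_t\|_\CH^2\ls(1+k^2)\|v\|_\CH^2+\|w^{\alpha/2}v_t\|^2 .
\]
Equation \eqref{ME} itself gives $\|w^{\alpha/2}v_t\|^2\ls(\|v\|_\CH+\|G\|_*)\|v_t\|_\CH$. Therefore $W=(1+t)^{b'}(\|w^{\alpha/2}v_t\|^2+\|v\|_\CH^2)$ satisfies
\[
W'+c(1+t)^{b'}\|v_t\|_\CH^2\ls k^2W+(1+t)^{b'}\big(\|v\|_\CH^2+\|G\|_*^2\big).
\]
As $\int k^2\le\delta^2$, Gronwall's lemma shows that $\|v_t\|_\CH^2$ may be added to the integrand in \eqref{low}. The choice $b'=0$ gives the second claim.

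\emph{Step 3: interpolation.} We have $w^{1-\beta}G=A^T(w\nabla\hat f+(\beta-\alpha)\hat f\nabla w)$. Multiplying \eqref{ME} by $w^{1-\beta}$ and using Lemma \ref{l:prod}(a), we find
\[
|w^rv_t|_{N-1}\ls\|v\|_{\CH_N}+|\hat f|_N+k\Xi .
\]
By \eqref{boot} and \eqref{kXi}, its norm in $L_2(0,T)$ is at most $C\delta$. Also $\int_0^T(1+t)^{1-\eta}k^2\le C_\eta\delta^2$ for every $\eta>0$.

Apply \eqref{I1} to $\nabla v$ and to $\hat f$, recalling that $|\hat f|_0\ls\|G\|_*$. Apply \eqref{I2} to $v_t$. Then use H\"older's inequality in time with \eqref{low}. As $b'\to b$ and $\eta\to0$, the resulting exponents of $1+t$ tend to
\[
\frac\beta{\beta+1}+b\Big(\frac1{\beta+1}-\frac5N\Big)=1+\frac1r\Big(1-\frac{5(\alpha+2)}N\Big)\qquad\text{and}\qquad b\Big(1-\frac5N\Big),
\]
respectively. Both exceed $1$ by \eqref{N}. In each case a positive power of \eqref{low} occurs. This proves the third claim for small $\sigma$.
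\end{proof}

\subsection{Estimates along particle paths}

In this subsection $O(R)$ stands for a function on $U$ with $|\cdot|_{\infty,2}\ls R(t)$. This class is preserved by $M_m$, $m>-1$, and by multiplication by smooth functions of $(y,X,\nabla X)$. By \eqref{sup}, the functions $v$, $\nabla_\tau v$ and $n_t$ are $O(R)$. Since $|w^{1/2}\nabla\xi|_{\infty,3}\le\delta$, Leibniz' rule gives
\begin{equation}\label{OR}
w\CT\big(\Phi(\nabla X)\nabla v\big)=O(R)\qquad\text{for every smooth }\Phi .
\end{equation}

\begin{Lemma}\label{l:ode}
Let $z=w^{-r}q\cdot n/|n|^2$. Then in $U$
\begin{equation}\label{ode}
\de_t\log J=\frac{J^\theta}\nu w^rz+O(R),\qquad z_t+\frac{J^{\theta-\gamma}}{\alpha\nu}w^rz=O(R).
\end{equation}
Moreover,
\begin{equation}\label{point}
\sup_{t\le T}\big([\xi]+|w^{1/2}\nabla\xi|_{\infty,3}\big)+\|k\|_\CK\ls\ep+(\delta\delta_*)^{1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
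\emph{Step 1: the equations.} Apply \eqref{traction} to $B=\Sigma$. By \eqref{ME} and \eqref{OR},
\begin{equation}\label{tr1}
\Sigma\nabla w=q+M_{\beta-1}\big(w^r(v_t+\kappa v)-w\CT\Sigma\big)=q+O(R).
\end{equation}
We have $\Sigma\nabla w=J^{-\theta}\tS(\nabla vA)n$ and $\nabla vA=J^{-1}\de_wv\otimes n+O(R)$. Hence
\begin{equation}\label{tr2}
J^{-1-\theta}\,\tS(\de_wv\otimes n)n=q+O(R).
\end{equation}
Take the scalar product with $n$ and use \eqref{symbol} and $\de_t\log J=\operatorname{tr}(\nabla vA)$. This gives the first equation in \eqref{ode}. By \eqref{q},
\begin{equation}\label{z}
z=\frac{J^{-\gamma}}{\alpha+1}+\frac{q_1\cdot n}{|n|^2}.
\end{equation}
Here $|q_1|_{\infty,2}\ls1$, and $\de_tq_1=O(R)$ by \eqref{OR}. Since $\gamma/(\alpha+1)=1/\alpha$, the second equation follows from the first.

The tangential part of $q$ is negligible. Indeed, $\de_w(w^\beta q)=G$ and $G\cdot Y_jX=w^\beta Y_j\hat f$, so
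\[
q\cdot Y_jX=M_{\beta-1}\big(wY_j\hat f+w\,q\cdot\de_wY_jX\big).
\]
By \eqref{tr1}, $w^{1/2}q=O(R)$. Also $|w^{1/2}\de_wY_jX|_{\infty,2}\ls1$. Thus $q\cdot Y_jX=O(R)$. The vectors $Y_jX$ span $n^\perp$, and so $q=w^rzn+O(R)$. With \eqref{tr2} and \eqref{symbol} we obtain, pointwise in $U$,
\begin{equation}\label{pw}
\sum_{|I|\le2}\big(|Z^Iq|+|Z^I\nabla v|\big)\ls w^r\sum_{|I|\le2}|Z^Iz|+R .
\end{equation}

\emph{Step 2: integration in time.} The damping coefficient in \eqref{ode} is at least $cw^r$. Its conormal derivatives of order at most two are bounded by $Cw^r$. For a small fixed $c_0>0$, the function $\hat z=\sum_{|I|\le2}c_0^{|I|}|Z^Iz|$ therefore satisfies
\[
\hat z_t+cw^r\hat z\le CR .
\]
Since $z=0$ when $\xi=0$, formula \eqref{z} gives $\hat z(0)\ls\ep$. Hence, at each point of $U$,
\begin{equation}\label{zhat}
\int_0^Tw^r\hat z\,dt\ls\ep+\delta_*,\qquad
\hat z(t)\ls\ep e^{-cw^rt}+\int_0^te^{-cw^r(t-\tau)}R(\tau)\,d\tau .
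\end{equation}
Integrate \eqref{pw} in time at a fixed point, and only then take the supremum. This gives $|\nabla\xi|_{\infty,2}\ls\ep+\delta_*$ in $U$. The same norm outside $U$, and the norms $|\xi|_{\infty,0}$ and $|w^{1/2}\nabla\xi|_{\infty,3}$, are at most $C(\ep+\int_0^TR)$. The first term in \eqref{point} is thus estimated.

\emph{Step 3: the estimate of $k$.} Put
\[
R_1(t)=\frac\ep{1+t}+\int_0^t\frac{R(\tau)}{1+t-\tau}\,d\tau .
\]
Both $w^re^{-cw^rt}$ and $\int_0^{w_0}w^{r-1}e^{-cw^rt}dw$ are at most $C/(1+t)$. So \eqref{zhat} gives
\[
w^r\hat z+\int_0^{w_0}w^{r-1}\hat z\,dw\ls R_1 .
\]
By \eqref{pw}, $|\nabla v|_{\infty,2}+|q|_{\infty,2}\ls R+R_1$.

It remains to estimate $\hat f=w^{r-1}f$. From $G\cdot\de_wX=\rb\,\de_wf$ we get
\[
w^r\de_wf=\big((D+\beta)q\big)\cdot\de_wX .
\]
This bounds $w^{r-1}Df$ by $C(R+R_1)$. Together with \eqref{pw} and \eqref{fLip}, it also gives
\[
|\de_wf|+|\de_wY_jf|\ls\hat z+\min\{\delta,w^{-r}R\}.
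\]
Integrate from $w$ to $w_0$, where $|f|+|Y_jf|\ls R$, and multiply by $w^{r-1}$. Since $r\ge1$, for any fixed $\eta\in(0,1)$,
\[
w^{r-1}\big(|f|+|Y_jf|\big)\ls R+R_1+\int_0^{w_0}\min\{\delta,R/w'\}\,dw'\ls R+R_1+\delta^\eta R^{1-\eta}.
\]
Altogether $k\ls R+R_1+\delta^\eta R^{1-\eta}$.

Lemma \ref{l:decay} gives $\|R\|_\CK\ls\delta_*$. By H\"older's inequality,
\[
\int_t^TR^{2-2\eta}\ls\delta_*^{2-2\eta}(1+t)^{\eta-(1+\sigma)(1-\eta)}.
\]
So $\|R^{1-\eta}\|_\CK\ls\delta_*^{1-\eta}$ for a small fixed $\eta\le1/2$. In $R_1$, the part $\tau<t/2$ of the integral is at most $C\delta_*/(1+t)$. For $\tau\ge t/2$ we use
\[
(1+t-\tau)^{-1}\le(1+\tau)^{\sigma/2}(1+t-\tau)^{-1-\sigma/2}.
\]
By Young's convolution inequality, the square of this part has integral over $(t,T)$ at most $C\int_{t/2}^T(1+\tau)^\sigma R^2\ls\delta_*^2/(1+t)$. Since $\delta_*\ls\delta$, this proves \eqref{point}.
\end{proof}

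\subsection{Linearization and nonlinear estimates at the highest order}

\begin{Lemma}\label{l:top}
We have $\int_0^T\big(\|v\|_{\CH_N}^2+|\hat f|_N^2\big)\,dt\ls\ep^2+\delta^4$.
\end{Lemma}

\begin{proof}
\emph{Step 1: a corrected unknown.} Put
\[
\psi_0=J^{-1}-1,\qquad\psi_1=J^{-1/\alpha}-1,\qquad\psi_2=\psi_1+\de_w\big(V(X)-V(y)\big),
\]
so that $\de_wf=D\psi_1+\psi_2$. These are smooth functions of $(y,\xi,\nabla\xi)$ which vanish when $\xi$ and $\nabla\xi$ do. By Lemma \ref{l:prod}(a),
\begin{equation}\label{psi}
|\psi_i|_{\infty,1}\ls\delta,\quad|\psi_i|_N\ls\Xi,\quad|\de_t\psi_i|_{\infty,1}\ls k,\quad|\de_t\psi_i|_N\ls\|v\|_{\CH_N}+k\Xi .
\end{equation}
Let $m=n-\nabla w$ and $\Lambda=\chi\rb J^{-1}\de_wf$. Since $A^T\nabla w=(1+\psi_0)\nabla w+m/J$,
\begin{equation}\label{split}
G=\rb\nabla f+\chi\rb\,\psi_0\de_wf\,\nabla w+m\Lambda+\rb(A^T-\mathbb I)\big((1-\chi)\nabla f+\chi\nabla_\tau f\big).
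\end{equation}

The second term contains a normal derivative of $f$ and a coefficient that need not be Lipschitz. We absorb it into the unknown. Define
\[
F_1=-\frac w\alpha M_{\alpha+1}(\psi_0\de_wf),\qquad F=f+\chi F_1 .
\]
Then $\int\chi_0F=0$. We have $\de_w(w^{\alpha+1}F_1)=-\alpha^{-1}w^{\alpha+1}\psi_0\de_wf$, which is the same as
\begin{equation}\label{key}
\rb\,\psi_0\de_wf=\rb\,\de_wF_1-(\alpha+1)\de_w(\rb F_1).
\end{equation}
Write $\rb F_1=w^\beta\hat F_1$. Then $\hat F_1=-\alpha^{-1}M_\beta\big(\psi_0(D+\beta-\alpha)\hat f\big)$, and Lemma \ref{l:aver} gives
\begin{equation}\label{F1}
|\hat F_1|_N\ls\delta|\hat f|_N+k\Xi .
\end{equation}

\emph{Step 2: the momentum equation.} By \eqref{split} and \eqref{key}, $G=\rb\nabla F+G_1$, where
\begin{align*}
G_1={}&m\Lambda+\rb(A^T-\mathbb I)\big((1-\chi)\nabla f+\chi\nabla_\tau f\big)\\
&-w^\beta\big(\chi\nabla_\tau\hat F_1+\hat F_1\nabla\chi\big)-(\alpha+1)\chi\nabla w\,\de_w(w^\beta\hat F_1).
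\end{align*}
The function $w^\beta\hat F_1$ vanishes on $\Gamma$, so its derivative carries no boundary term. The second term of $G_1$ contains only conormal derivatives of $f$. By \eqref{dual}, Lemma \ref{l:prod}(a) and \eqref{F1},
\[
\|G_1-m\Lambda\|_{*,N}\ls\delta|\hat f|_N+k\Xi .
\]

For $m\Lambda$ we use Lemma \ref{l:mult}. The field $m$ is a polynomial in $\nabla_\tau\xi$ without constant term. Hence
\[
|m|_{\infty,1}+|\de_wm|_{\infty,1}\ls\delta,\qquad|m|_N+|\de_wm|_{N-1}\ls\Xi .
\]
We have $Z^I\Lambda\in L_1$ for $|I|<N$ by \eqref{psi}. By \eqref{key},
\[
\Lambda=\chi\,\mathbf e\cdot\rb\nabla F+\chi\rb\,\de_w\big((1-\chi)F_1\big)-(\alpha+1)\chi\,\de_w(w^\beta\hat F_1),
\]
so $\|\Lambda\|_{*,N}\ls\|F\|_{\CF_N}+|\hat F_1|_N$. With $\tilde n=\chi n/|n|^2$ we also have $\Lambda=(G-\rb A^T\nabla_\tau f)\cdot\tilde n$. Integration by parts gives
\[
\CI\Lambda=q\cdot\tilde n-M_{\beta-1}\big(q\cdot D\tilde n+wA^T\nabla_\tau\hat f\cdot\tilde n\big),
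\]
and therefore $|\CI\Lambda|_{\infty,1}\ls k$. Lemma \ref{l:mult} yields
\[
\|m\Lambda\|_{*,N}\ls\delta\big(\|F\|_{\CF_N}+|\hat f|_N\big)+k\Xi .
\]
Finally, $\Theta$ from \eqref{Theta} satisfies $|\Theta|_N\ls\delta\|v\|_{\CH_N}+k\Xi$. Thus \eqref{lin2} holds with $\mathbf f=\dv(w^\beta\Theta)-G_1$, and
\begin{equation}\label{rhs1}
\|\mathbf f\|_{*,N}\ls\delta\big(\|v\|_{\CH_N}+|\hat f|_N+\|F\|_{\CF_N}\big)+k\Xi .
\end{equation}

\emph{Step 3: the equation for $F$.} Differentiating \eqref{f} and $F_1$ in time gives \eqref{lin3} with
\begin{align*}
g_1&=\de_t\psi_1+\frac1\alpha\dv v-\frac\chi\alpha M_{\alpha+1}\de_t\big(\psi_0(D\psi_1+\psi_2)\big),\\
g_2&=\big(\nabla V(X)-\nabla V(y)\big)\cdot v-\ell' .
\end{align*}
The sum of the first two terms of $g_1$ is linear in $\nabla v$, with coefficients that vanish for $\nabla\xi=0$. For the third term we use \eqref{bil} and \eqref{psi}. For $g_2$ we use Lemma \ref{l:prod}(a) and \eqref{Gt}. The result is
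\begin{equation}\label{rhs2}
|g_1|_N+\|g_2\|_{\CH_N}\ls\delta\|v\|_{\CH_N}+k\Xi+\|v\|_\CH .
\end{equation}
In the same way, $F(0)=w\tilde g_1+\tilde g_2$ with $|\tilde g_1|_N+\|\tilde g_2\|_{\CH_N}\ls\ep$. So the initial terms in Proposition \ref{p2} are at most $C\ep^2$.

Insert \eqref{rhs1} and \eqref{rhs2} in Proposition \ref{p2}. By \eqref{boot}, \eqref{kXi} and Lemma \ref{l:decay},
\[
\int_0^T\big(\|v\|_{\CH_N}^2+\|F\|_{\CF_N}^2\big)\ls\ep^2+\delta^4+\delta^2\int_0^T\|F\|_{\CF_N}^2 .
\]
The last term is finite by \eqref{lin3} and \eqref{rhs2}, and is absorbed. Since $|\hat f|_N\ls\|F\|_{\CF_N}+|\hat F_1|_N$, estimate \eqref{F1} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

By Lemmas \ref{l:ode} and \ref{l:top}, assumption \eqref{boot} implies
\[
\CN(T)\le C\big(\ep+\delta^2+\delta(\ep/\delta)^{\sigma/2}\big).
\]
Take $\delta=K_0\ep$. Choose first $K_0$ large and then $\ep_0$ small. Then $\delta\le\delta_1$, and both $\CN(0+)$ and the right-hand side above are at most $\delta/2$. By continuity, $\CN(T)\le\delta/2$ on the whole interval of existence. With Lemma \ref{l:decay} this gives $\|v\|_{\CY(T)}\ls\ep$ and $[\xi]\le\delta_0$. By Theorem \ref{t1}, the solution is global.

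Estimate \eqref{res1} follows from the bound on $\CN$ and \eqref{fLip}. Estimate \eqref{res2} is contained in Lemmas \ref{l:Loj} and \ref{l:decay}.

For \eqref{res3}, let $\tilde f=f+\ell=(\vr^{\gamma-1}-w)\circ X$ and $\lambda=\sup|\tilde f|\ls\ep$. The Lipschitz constant of $\tilde f$ is at most $C\ep$. Hence, within distance $C\lambda$ of a maximum point of $|\tilde f|$, there is a ball of radius $\lambda$ on which $w\ge4\lambda$ and $|\tilde f|\ge\lambda/2$. On this ball the density of potential energy is the left side of \eqref{Breg} with $\tilde f$ in place of $f$, and it is at least $c\lambda^{\alpha+2}$. Thus $\lambda^{d+\alpha+2}\ls\CE$.

In $\Omega_t$ we have $|\vr^{\gamma-1}-\rb^{\gamma-1}|\le\lambda$. In $\Omega\setminus\Omega_t$ we have $w\le\lambda$, by the extension used in Lemma \ref{l:Loj}. Finally $|w|\le\lambda$ on $\Gamma_t$, and each curve $s=\mathrm{const}$ crosses $\Gamma_t$. This gives \eqref{res3}. \qed

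\subsection{Proof of Theorem \ref{t3}}

(i) Let $\phi\in C_c^\infty([0,1))$ be equal to $1$ near $0$. For small $\lambda$ take
\[
v_0=0,\qquad\xi_0=\ep'\,w\,\phi(w/\lambda)\,\mathbf e .
\]
Then $\|\xi_0\|_\CX\ls\ep'$ uniformly in $\lambda$, so \eqref{small} holds with $\ep'=c\ep$. The function $f(0)$ is uniformly Lipschitz and supported in $\{w\le\lambda\}$. Hence $\ep_*\to0$ as $\lambda\to0$. By Lemma \ref{l:decay} with $\delta=K_0\ep$, also $\int_0^\infty R\,dt\to0$.

On $\Gamma$ we have $X_0=\mathrm{id}$, $n=\nabla w$ and $J=1+\ep'$. By \eqref{z}, the continuous function $z(0)$ equals $((1+\ep')^{-\gamma}-1)/(\alpha+1)$ there. Solve the second equation in \eqref{ode}. In a neighbourhood of $\Gamma$, and for $tw^r\le2$, we get
\[
|z(t)|\ge2c_1\ep'-C\int_0^\infty R\,d\tau,
\]
with $c_1>0$ independent of $\lambda$. Fix $\lambda$ so small that the right side is at least $c_1\ep'$. For large $t$ the first equation in \eqref{ode} then gives
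\[
|\de_\tau\log J|\ge\frac{c\ep'}t-CR(\tau)\qquad\text{for }t\le\tau\le2t,\quad\frac1{2t}\le w^r\le\frac1t .
\]
Since $\de_\tau\log J=(\dv u)\circ X$ and $R$ is integrable, $\|\dv u\|_{L_\infty}$ is not integrable in time. Moreover $\CD\ge c\int w^\beta|\de_\tau\log J|^2$ and $\int_t^{2t}R^2=o(1/t)$. So for large $t$,
\[
\CE(t)\ge\int_t^{2t}\CD\,d\tau\ge c\,\ep'^2\,t^{-1-(\beta+1)/r}=c\,\ep'^2\,t^{-b}.
\]

(ii) If $\omega>0$, then $\varphi$ is constant and $\nabla V(y+a\varphi)=\nabla V(y)+a\omega^2\varphi$ for small $a$. Hence $X=y+\ep'\varphi\cos\omega t$ solves \eqref{ME}, with constant positive energy. For a parabolic basin this is Thacker's planar oscillation \cite{Th}.

If $\omega=0$, then $\varphi\cdot\nabla V=0$ near $\overline\Omega$. Testing \eqref{i2} with $\varphi$ shows that $\int\vr u\cdot\varphi\,dx$ is conserved while $\Omega_t$ stays in that neighbourhood. For $\xi_0=0$ and $v_0=\ep'\varphi$ this quantity is nonzero, which is incompatible with \eqref{res1} and \eqref{res2}. \qed

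\end{document}
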